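\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{example}{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbf C}
\newcommand{\p}{\partial}
\newcommand{\e}{\epsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{\bf On the CR transversality of holomorphic maps\\ between hypersurfaces of the same signature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Baouendi and Huang conjectured that a holomorphic map between Levi non-degenerate hypersurfaces of the same signature $\ell>0$ is either CR transversal or totally degenerate. This is now known to be true for hyperquadric targets and false in general. We determine the targets for which it is true: in every positive codimension, they are exactly those whose Chern-Moser-Weyl curvature is semi-negative on the null cone of the Levi form. For an arbitrary target, we show that a map which is not CR transversal at a point must be constant on an analytic set of codimension at most $\ell$ through that point. This bound is sharp. In particular, finite maps are always CR transversal.
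\end{abstract}

\section{Introduction and the main theorems}

Consider real hypersurfaces $M\subset\C^n$ and $\tilde M\subset\C^N$, and a holomorphic map $F$, defined near $p\in M$, with $F(M)\subset\tilde M$. One calls $F$ \emph{CR transversal} at $p$ if
$$T^{(1,0)}_{F(p)}\tilde M+dF(T_p^{(1,0)}\C^n)=T^{(1,0)}_{F(p)}\C^N .$$
For a defining function $\tilde\rho$ of $\tilde M$, this says that $d(\tilde\rho\circ F)(p)\neq0$. At the other extreme, $F$ is \emph{totally degenerate} at $p$ if it maps a neighborhood of $p$ in $\C^n$ into $\tilde M$. A Levi non-degenerate hypersurface has \emph{signature} $\ell$ if $\ell$ is the smaller of the numbers of negative and of positive Levi eigenvalues. The model is the hyperquadric
$$H^n_\ell=\{(z,w)\in\C^{n-1}\times\C:\ \Im w=|z|^2_\ell\},$$
where $\langle a,\bar b\rangle_\ell=-\sum_{j\le\ell}a_j\bar b_j+\sum_{j>\ell}a_j\bar b_j$ and $|a|_\ell^2=\langle a,\bar a\rangle_\ell$.

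In signature zero, the Hopf lemma makes every nonconstant map CR transversal. For the case $n=N$ we refer to Baouendi-Rothschild \cite{BR} and Ebenfelt-Rothschild \cite{ER}. For $n<N$, Baouendi-Ebenfelt-Rothschild \cite{BER} gave conditions for transversality at generic points, and Ebenfelt-Son \cite{ES} gave conditions for transversality at all points when the codimension is small. Baouendi-Huang \cite{BH} proved that a map between hyperquadrics of the same positive signature is CR transversal unless it is totally degenerate. They then proposed the following (see \cite{HZ3}).

\medskip\noindent
{\bf Conjecture (Baouendi-Huang).} {\it A holomorphic map between connected real analytic Levi non-degenerate hypersurfaces of the same signature $\ell>0$ is either a local CR embedding or totally degenerate.}
\medskip

For the target $H^N_\ell$, Huang-Zhang proved this at non-umbilical points when $N=n+1$ \cite{HZ2}, and then at all points when $N-n<\frac{n-1}2$ \cite{HZ3}. Huang-Zhu \cite{HZhu} reached $N-n<n-1$. Recently Huang-Zhang-Zhu \cite{HZZ} removed the restriction on the codimension. They also disproved the conjecture for general targets, by an example with $(n,N,\ell)=(4,5,1)$. Their positive result uses the $U(N-1,\ell)$-symmetry of the target in an essential way.

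We show that the validity of the conjecture is governed by the sign of the curvature of the target. Throughout the paper,
$$0<\ell\le\tfrac{n-1}2,\qquad n<N,$$
and smooth means $C^\infty$. Let $\tilde M\subset\C^N$ be smooth and Levi non-degenerate of signature $\ell$. By \cite{CM}, in normal coordinates centered at $q\in\tilde M$ it is given by
\begin{equation}\label{cm}
\Im\tilde w=|\tilde z|_\ell^2-\tfrac14\mathcal S_q(\tilde z)+O(5),
\end{equation}
where $\mathcal S_q$, of bi-degree $(2,2)$, is the Chern-Moser-Weyl curvature function. We call $\tilde M$ \emph{semi-negative} at $q$ if
$$\mathcal S_q(v)\le0\quad\text{whenever}\quad |v|_\ell^2=0 .$$
Since $\ell<\frac{N-1}2$, this does not depend on the coordinates. The condition was introduced by Huang-Zhang \cite{HZ1}, as a necessary condition for embeddability into a hyperquadric of the same signature.

\begin{theorem}\label{T1}
Let $M\subset\C^n$ be a $C^2$ hypersurface and $\tilde M\subset\C^N$ a smooth hypersurface, both Levi non-degenerate of signature $\ell$. Let $F$ be holomorphic near $p\in M$ with $F(M)\subset\tilde M$. If $\tilde M$ is semi-negative at all points near $F(p)$, then $F$ is either CR transversal or totally degenerate at $p$.
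\end{theorem}

The curvature hypothesis cannot be dropped for any target.

\begin{theorem}\label{T2}
Let $\tilde M\subset\C^N$ be a smooth Levi non-degenerate hypersurface of signature $\ell$ that is not semi-negative at $q$. Let $2\ell+1\le n<N$ and $2\le k<\infty$. Then there are a germ $(M,0)$ of a $C^k$ Levi non-degenerate hypersurface of signature $\ell$ in $\C^n$ and a holomorphic map $F:(M,0)\to(\tilde M,q)$ that is neither CR transversal nor totally degenerate at $0$. If $\tilde M$ is real analytic, then $M$ can be taken real analytic.
\end{theorem}

\begin{corollary}\label{C}
Fix a real analytic Levi non-degenerate hypersurface $\tilde M\subset\C^N$ of signature $\ell$, and fix $n$ with $2\ell+1\le n<N$. The Baouendi-Huang conjecture holds for all maps from hypersurfaces in $\C^n$ into $\tilde M$ if and only if $\tilde M$ is semi-negative at every point.
\end{corollary}

Hyperquadrics have $\mathcal S\equiv0$, so Theorem \ref{T1} contains the transversality theorems for the target $H^N_\ell$ quoted above. It also covers targets that cannot be embedded in any hyperquadric (Example \ref{E1}). Our last theorem is the form of the conjecture that survives for an arbitrary target.

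\begin{theorem}\label{T3}
Let $M\subset\C^n$ and $\tilde M\subset\C^N$ be smooth Levi non-degenerate hypersurfaces of signature $\ell$, and let $F$ be holomorphic near $p\in M$ with $F(M)\subset\tilde M$. If $F$ is not CR transversal at $p$, then every irreducible component of the germ of $F^{-1}(F(p))$ at $p$ has dimension at least $n-\ell$. In particular, $F$ is CR transversal at $p$ if and only if it is finite at $p$.
\end{theorem}

The bound $n-\ell$ is attained (Example \ref{E2}). Without any assumption on the signatures, transversality of finite maps between Levi non-degenerate hypersurfaces was proved in \cite{ES} for $N\le2n-4$, and was shown there to fail in large codimension.

As in \cite{HZ2,HZ3,HZZ}, the proof of Theorem \ref{T1} uses a rescaling. However, we do not rescale the target, and we do not look for a limit map. We pass to the limit only in the scalar function $\tilde\rho\circ F$. The Gauss equation and the sign of the curvature force the limit function to have no torsion in null directions, and this is possible only if $\tilde\rho\circ F$ vanishes to first order. Theorem \ref{T2} is proved by blowing up $q$ inside its Segre variety. The resulting map is a scalar function times a vector with last component zero, as in the example of \cite{HZZ}. Theorem \ref{T3} rests on the Hartogs phenomenon and the classical Hopf lemma.

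Section 2 contains the notations and the curvature inequality. In Section 3 we study the leading term of $\tilde\rho\circ F$. The theorems are proved in Section 4, which ends with examples.

\section{Notations and a Gauss-type inequality}

Subscripts denote partial derivatives, repeated indices are summed, and $\p\bar\p r(X,\bar X)=r_{j\bar k}X^j\bar X^k$. Let $r$ be a smooth real function near $x\in\C^m$. We call $r$ \emph{non-degenerate} at $x$ if $r(x)=0$, $dr(x)\ne0$, and the Levi form of $r$ at $x$ is non-degenerate. A vector $v$ is \emph{null} if $r_jv^j=0$ and $\p\bar\p r(v,\bar v)=0$ at $x$.

Assume that $r$ is non-degenerate at $x$. Define a Hermitian form on $\C\oplus\C^m$ by
$$h_r\big((s,X),(s',Y)\big)=\bar s'\,r_jX^j+s\,r_{\bar k}\bar Y^k+r_{j\bar k}X^j\bar Y^k .$$
It is the orthogonal sum of the Levi form and a hyperbolic plane. So it is non-degenerate, with one more negative eigenvalue than the Levi form. Define $e_r\in\C\oplus\C^m$ and $\kappa_r\in\mathbf R$ by
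$$h_r((s,X),e_r)=s\quad\text{for all }(s,X),\qquad \kappa_r=h_r(e_r,e_r).$$

Fix $v\in\C^m$. For a holomorphic curve $\gamma$ with $\gamma(0)=x$, $\gamma'(0)=v$ and $\gamma''(0)=X$, put
\begin{equation}\label{E}
E_{r,v}(s,X)=\p_t^2\p_{\bar t}^2\Big(\big|1+\tfrac12st^2\big|^2\,r(\gamma(t))\Big)\Big|_{t=0}.
\end{equation}
By the chain rule,
$$E_{r,v}(s,X)=r_{jk\bar p\bar q}v^jv^k\bar v^p\bar v^q+2\Re\big(\bar s\,r_{jk}v^jv^k+r_{jk\bar p}v^jv^k\bar X^p\big)+h_r\big((s,X),(s,X)\big).$$
Hence $E_{r,v}$ has a unique critical point $\Gamma_r(v)=(\tau_r(v),A_r(v))$. If $R_r(v)$ denotes the critical value, then
\begin{equation}\label{sq}
E_{r,v}(\Gamma_r(v)+\xi)=R_r(v)+h_r(\xi,\xi).
\end{equation}
In terms of $\gamma$, the point $(\tau,\gamma''(0))$ is critical exactly when
\begin{equation}\label{crit}
(r\circ\gamma)_{tt}(0)=0,\qquad (r_{\bar p}\circ\gamma)_{tt}(0)=-\tau\,r_{\bar p}(x)\quad(1\le p\le m).
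\end{equation}
In that case $R_r(v)=(r\circ\gamma)_{tt\bar t\bar t}(0)$.

The quantities $\tau_r(v)$, $R_r(v)$ and $\kappa_r$ depend continuously on $v$ and on the $4$-jet of $r$ at $x$, and $\tau_r(0)=0$. By \eqref{E}, $R_r(v)$ does not depend on the holomorphic coordinates. For a real constant $c\ne0$,
\begin{equation}\label{scale}
\tau_{cr}=\tau_r,\qquad R_{cr}=cR_r,\qquad\kappa_{cr}=c^{-1}\kappa_r .
\end{equation}

Up to normalization, $\tau_r$ and $\kappa_r$ play the roles of the pseudohermitian torsion and the transverse curvature. The next lemma is a version of the transformation laws in \cite{L}. The proposition after it comes from Gauss equations of the kind found in \cite{EHZ,HZ1} and, for the torsion, in \cite{S}. We give direct proofs, so these identifications are not needed.

\begin{lemma}\label{conf}
Let $v$ be null at $x$, and let $\gamma$ be a holomorphic curve with $\gamma(0)=x$, $\gamma'(0)=v$, $\gamma''(0)=A_r(v)$. If $a$ is smooth and real with $a(x)\ne0$, then
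$$R_{ar}(v)=a(x)R_r(v),\qquad \tau_{ar}(v)=\tau_r(v)+a(x)\Big(\frac1{a\circ\gamma}\Big)_{tt}(0).$$
\end{lemma}

\begin{proof}
Write $\tau=\tau_r(v)$ and $\varphi=r\circ\gamma$. Since $v$ is null, $\varphi$, $\varphi_t$ and $\varphi_{t\bar t}$ vanish at $0$. By \eqref{crit}, $\varphi_{tt}(0)=0$ and $\varphi_{tt\bar t}(0)=-\tau r_{\bar p}\bar v^p=0$. Thus the Taylor series of $\varphi$ equals $\frac14R_r(v)|t|^4$ modulo $(t^3,\bar t^3)$.

Let primes denote $\p_t$ along $\gamma$ at $t=0$. Put $u=ar$, $c=a'/a$ and $\gamma_1(t)=\gamma(t-ct^2)$. Then
\begin{equation}\label{mod}
u\circ\gamma_1\equiv\tfrac14a(x)R_r(v)|t|^4\mod(t^3,\bar t^3).
\end{equation}
We have $u_{\bar p}=ar_{\bar p}+a_{\bar p}r$ and $r=r'=r''=0$. Therefore
\begin{align*}
(u_{\bar p}\circ\gamma_1)_{tt}(0)&=u_{\bar p}''-2cu_{\bar p}'
=a''r_{\bar p}+2a'r_{\bar p}'-a\tau r_{\bar p}-2c(a'r_{\bar p}+ar'_{\bar p})\\
&=-\big(\tau+a(1/a)''\big)u_{\bar p}(x).
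\end{align*}
So $u$ and $\gamma_1$ satisfy \eqref{crit} with $\tau$ replaced by $\tau+a(1/a)''$. This gives $\tau_u(v)$, and \eqref{mod} gives $R_u(v)$.
\end{proof}

For the defining function $r=-\Im\tilde w+|\tilde z|^2_\ell-\frac14\mathcal S_q+O(5)$ of \eqref{cm}, we get $\Gamma_r=0$ and $R_r((v,0))=-\mathcal S_q(v)$ at the origin. Let $\tilde\rho$ be any smooth defining function of $\tilde M$ with $\ell$ negative Levi eigenvalues. It is a positive multiple of $r$, so Lemma \ref{conf} yields
\begin{equation}\label{sign}
\tilde M\text{ is semi-negative at }q\iff R_{\tilde\rho}(v)\ge0\text{ for all null }v\text{ at }q .
\end{equation}
For $\rho_0=-\Im w+|z|_\ell^2$, we have $\Gamma_{\rho_0}=0$ and $R_{\rho_0}=0$ at every point of $H_\ell^n$.

\begin{proposition}\label{gauss}
Let $G$ be a holomorphic map near $x$. Assume that $r$ is non-degenerate at $G(x)$ and that $u=r\circ G$ is non-degenerate at $x$. Assume also that the Levi form of $u$ has at least as many negative eigenvalues as that of $r$. Then $dG_x$ is injective. Moreover, for every $v$, with $\tilde v=dG_x(v)$,
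$$|\tau_u(v)-\tau_r(\tilde v)|^2\le\big(R_u(v)-R_r(\tilde v)\big)\big(\kappa_r-\kappa_u\big),$$
and both factors on the right are nonnegative.
\end{proposition}

\begin{proof}
The map $J(s,X)=(s,dG_x(X))$ is an isometry from $h_u$ to $h_r$, so it is injective. Its image $V$ is non-degenerate. By the hypothesis on the eigenvalues, $h_r$ is positive definite on $V^\perp$.

Let $\xi_0=(0,G_{jk}v^jv^k)$. By \eqref{E}, $E_{u,v}(\xi)=E_{r,\tilde v}(J\xi+\xi_0)$. Put $\beta=J\Gamma_u(v)+\xi_0-\Gamma_r(\tilde v)$. Then \eqref{sq} gives
$$R_u(v)+h_u(\xi,\xi)=R_r(\tilde v)+h_r(\beta+J\xi,\beta+J\xi)\quad\text{for all }\xi .$$
Hence $\beta\in V^\perp$ and $h_r(\beta,\beta)=R_u(v)-R_r(\tilde v)$.

Since $J$ preserves the first coordinate, $\eta=e_r-Je_u$ also lies in $V^\perp$. Thus $h_r(\eta,\eta)=\kappa_r-\kappa_u$ and
$$h_r(\beta,\eta)=h_r(\beta,e_r)=\tau_u(v)-\tau_r(\tilde v).$$
Now apply the Cauchy-Schwarz inequality in $V^\perp$.
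\end{proof}

In particular, a CR transversal map between hypersurfaces of signature $\ell$ is a local embedding.

\section{The leading term of $\tilde\rho\circ F$}

In this section $M$ is of class $C^2$, $\tilde M$ is smooth, both are Levi non-degenerate of signature $\ell$, and $F:(M,0)\to(\tilde M,0)$ is holomorphic. No curvature condition is assumed. We use the basic theory of analytic sets as in \cite{C}.

Write $Z=(z,w)$ and $\tilde Z=(\tilde z,\tilde w)$. Multiplying a defining function by an affine function adjusts the Hermitian quadratic terms that involve the normal variable. A quadratic change of coordinates then removes the pluriharmonic quadratic terms. So we may choose coordinates and defining functions with
\begin{equation}\label{norm}
\rho=\rho_0+o(|Z|^2),\qquad \tilde\rho=-\Im\tilde w+|\tilde z|_\ell^2+|\tilde w|^2+O(|\tilde Z|^3),
\end{equation}
and with $\rho$ smooth if $M$ is smooth. Write
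$$F=(f_1,\dots,f_{N-1},g),\qquad f_-=(f_1,\dots,f_\ell),\qquad u=\tilde\rho\circ F .$$
The function $u$ is smooth and vanishes on $M$. By \eqref{norm}, at all points near $0$ and for all $(1,0)$-vectors $X$,
\begin{equation}\label{pos}
Xf_-=0\quad\Longrightarrow\quad\tfrac12|XF|^2\le\p\bar\p u(X,\bar X)\le2|XF|^2 .
\end{equation}
For $\sigma=\pm1$ put $\psi_\sigma=\sigma\rho-2\rho^2$. Near $0$ it has the same sign as $\sigma\rho$, and
\begin{equation}\label{psi}
\psi_\sigma=-\Im(\sigma w-iw^2)+\sigma|z|_\ell^2-|w|^2+o(|Z|^2).
\end{equation}
Since $n-1-\ell\ge\ell$, the complex Hessians of both functions $\psi_\sigma$ have at least $\ell+1$ negative eigenvalues near $0$. We first recall the usual minimum principle for such functions.

\begin{lemma}\label{min}
(1) Let $A$ be an analytic set in an open subset of $\C^n$ with $\dim_xA\ge n-\ell$. Let $\psi$ be a $C^2$ function whose complex Hessian at $x$ has at least $\ell+1$ negative eigenvalues. Then $\psi|_A$ has no local minimum at $x$.

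(2) Let $A$ be an irreducible analytic germ at $0$ of dimension at least $n-\ell$, and let $A'$ be a proper analytic subgerm. Then $A\setminus A'$ meets $M$ arbitrarily close to $0$.
\end{lemma}

\begin{proof}
(1) Take an affine $(\ell+1)$-plane through $x$ on which the Hessian is negative definite. It meets $A$ in positive dimension at $x$. So the intersection contains a nonconstant holomorphic disc centered at $x$. Along this disc $\psi$ is superharmonic, and is not constant near the center.

(2) The germ has arbitrarily small representatives in which $A\setminus A'$ is connected and dense. If one of these sets misses $M$, then $\sigma\rho\ge0$ on $A$ for some $\sigma$. So $\psi_\sigma|_A$ has a local minimum at $0$, contrary to (1).
\end{proof}

\begin{lemma}\label{low}
If the generic rank of $F$ is at most $\ell$, then $F$ is totally degenerate at $0$.
\end{lemma}

\begin{proof}
Every fiber of $F$ has dimension at least $n-\ell$ at each of its points. Choose a small ball $B=\{|Z|<\alpha\}$ and $\nu>0$ such that, on $\bar B$, we have $|\rho|<\frac12$ and both functions $\psi_\sigma+\nu|Z|^2$ satisfy the hypothesis of Lemma \ref{min}(1). Let $x$ satisfy $|\rho(x)|+\nu|x|^2<\nu\alpha^2$, and let $A$ be the connected component of $F^{-1}(F(x))\cap\bar B$ containing $x$.

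Suppose that $A$ misses $M$. Then $\psi_\sigma>0$ on $A$ for some $\sigma$. The function $\psi_\sigma+\nu|Z|^2$ exceeds $\nu\alpha^2$ on $A\cap\p B$ and is less than $\nu\alpha^2$ at $x$. So its minimum over $A$ is attained in $B$, contrary to Lemma \ref{min}(1). Hence $A$ meets $M$, and $F(x)\in\tilde M$.
\end{proof}

Give $z$ the weight $1$ and $w$ the weight $2$. Put $\delta_\e(z,w)=(\e z,\e^2w)$, $F_\e=F\circ\delta_\e$ and $H=H^n_\ell$. The point of the next lemma is that $\rho_0$ divides the leading term of $u$ exactly once.

\begin{lemma}\label{lead}
If the generic rank of $F$ is greater than $\ell$, then the Taylor series of $u$ at $0$ is not zero. Its lowest weighted homogeneous part has the form $P=b\rho_0$, where $b$ is a real weighted homogeneous polynomial with $b|_H\not\equiv0$.
\end{lemma}

\begin{proof}
Let $s\le\ell$ be the generic rank of $f_-$. After reordering, $\omega=df_1\wedge\dots\wedge df_s\not\equiv0$, with $\omega=1$ if $s=0$. Where $\omega\ne0$, its kernel is that of $df_-$. Since $F$ has generic rank greater than $s$, Cramer's rule gives a holomorphic vector field $X$ near $0$ with $Xf_-\equiv0$ and $XF\not\equiv0$. By \eqref{pos}, $u$ cannot vanish to infinite order at $0$.

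Let $d$ be the weighted degree of $P$. As $\e\to0^+$,
\begin{equation}\label{conv}
u_\e:=\e^{-d}u\circ\delta_\e\longrightarrow P\quad\text{in }C^\infty_{loc}(\C^n),
\end{equation}
and $\e^{-2}\rho\circ\delta_\e\to\rho_0$ locally uniformly. Each point of $H$ is therefore a limit of zeros of $\rho\circ\delta_\e$, and so $P|_H=0$. Dividing by $\rho_0$ as a polynomial in $\Im w$, we get $P=b\rho_0^m$, with $m\ge1$ and $b$ a real weighted homogeneous polynomial such that $b|_H\not\equiv0$.

Suppose that $m\ge2$. Then, locally,
\begin{equation}\label{hess}
\p\bar\p P(X,\bar X)=m(m-1)\,b\,\rho_0^{m-2}|X\rho_0|^2+O(|\rho_0|^{m-1}|X|^2).
\end{equation}
For a suitable integer $k$, the forms $\omega_\e=\e^{-k}\delta_\e^*\omega$ converge locally uniformly to a holomorphic form $\omega_0\not\equiv0$. Choose an index set $I$ such that the coefficient of $dZ^I$ in $\omega_0$ is not identically zero. Choose a small ball $V$, centered at a point of $H$, such that this coefficient and $b$ have no zeros on $\bar V$. For small $\e$, the kernel of $\omega_\e$ on $V$ has a holomorphic frame
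$$X_j^\e=\frac\p{\p Z_j}+\sum_{i\in I}c^\e_{ij}\frac\p{\p Z_i},\qquad j\notin I .$$
Up to sign, each $c_{ij}^\e$ is a coefficient of $\omega_\e$ divided by the coefficient of $dZ^I$. Hence the $X_j^\e$ converge uniformly to linearly independent holomorphic fields $X_j$.

By \eqref{pos} and \eqref{conv}, the holomorphic maps $\e^{-d/2}X_j^\e F_\e:V\to\C^N$ are uniformly bounded. Along a subsequence they converge to holomorphic maps $G_j$. Passing to the limit in \eqref{pos}, we obtain
\begin{equation}\label{comp}
\tfrac12\Big|\sum\lambda_jG_j\Big|^2\le\p\bar\p P(X,\bar X)\le2\Big|\sum\lambda_jG_j\Big|^2\quad\text{on }V,\ \text{ for }X=\sum\lambda_jX_j .
\end{equation}
By \eqref{hess} and \eqref{comp}, the matrix with columns $G_j$ has rank at most one on $H\cap V$. Its $2\times2$ minors are holomorphic, so it has rank at most one on all of $V$. It has $n-s\ge2$ columns. Thus there are holomorphic functions $\lambda_j$ on $V$, not all identically zero, with $\sum\lambda_jG_j\equiv0$.

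The holomorphic field $X=\sum\lambda_jX_j\not\equiv0$ satisfies $\p\bar\p P(X,\bar X)\equiv0$ by \eqref{comp}. Divide \eqref{hess} by $\rho_0^{m-2}$ and let the point tend to $H$. This gives $X\rho_0=0$ on $H\cap V$. Applying the CR vector fields of $H$ to this identity, we see that $X$ lies in the kernel of the Levi form. So $X=0$ on $H\cap V$, and hence $X\equiv0$. This contradiction shows that $m=1$.
\end{proof}

\section{Proof of the main theorems}

\begin{proof}[\bf Proof of Theorem \ref{T1}]
We use the notations of Section 3 and assume that $F$ is not totally degenerate at $p=0$. By Lemmas \ref{low} and \ref{lead}, \eqref{conv} holds with $P=b\rho_0$ and $b|_H\not\equiv0$.

Let $x\in H$ with $b(x)\ne0$, and let $v\ne0$ be null at $x$. We claim that
\begin{equation}\label{tors}
\tau_P(v)=0 .
\end{equation}
The function $P$ is non-degenerate at $x$. Whatever the sign of $b(x)$, its Levi form has at least $\ell$ negative eigenvalues. By \eqref{conv} and the implicit function theorem, there are zeros $x_\e\to x$ of $u_\e$ and vectors $v_\e\to v$ that are null for $u_\e$ at $x_\e$. For small $\e$, $u_\e$ is non-degenerate at $x_\e$ with at least $\ell$ negative Levi eigenvalues.

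Since $\tilde\rho\circ F_\e=\e^du_\e$, the vector $\tilde v_\e=dF_\e(v_\e)$ is null for $\tilde\rho$ at $F_\e(x_\e)$. Also $F_\e(x_\e)\to0$ and $\tilde v_\e\to0$. By the hypothesis and \eqref{sign}, $R_{\tilde\rho}(\tilde v_\e)\ge0$. Proposition \ref{gauss} and \eqref{scale} now give
\begin{align*}
|\tau_{u_\e}(v_\e)-\tau_{\tilde\rho}(\tilde v_\e)|^2
&\le\big(\e^dR_{u_\e}(v_\e)-R_{\tilde\rho}(\tilde v_\e)\big)\big(\kappa_{\tilde\rho}-\e^{-d}\kappa_{u_\e}\big)\\
&\le R_{u_\e}(v_\e)\big(\e^d\kappa_{\tilde\rho}-\kappa_{u_\e}\big).
\end{align*}
The second step uses that the last factor is nonnegative. As $\e\to0$, $\kappa_{\tilde\rho}$ stays bounded and $\tau_{\tilde\rho}(\tilde v_\e)\to0$. Hence $|\tau_P(v)|^2\le-R_P(v)\kappa_P$. By Lemma \ref{conf}, $R_P(v)=b(x)R_{\rho_0}(v)=0$. This proves \eqref{tors}.

The line $\gamma(t)=x+tv$ lies in $H$, and $v$ is null at each of its points. Apply \eqref{tors} at $\gamma(t)$ for small $t$. Since $\Gamma_{\rho_0}=0$, Lemma \ref{conf} shows that the real function $\phi=1/(b\circ\gamma)$ satisfies $\phi_{tt}=0$ near $0$. Then also $\phi_{\bar t\bar t}=0$, so $\phi$ is a polynomial in $t$ and $\bar t$. Its reciprocal $b\circ\gamma$ is a polynomial as well. Therefore both are constant, and $b_j(x)v^j=0$.

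As $\ell>0$, the null vectors span $T^{(1,0)}_xH$. So every $(1,0)$-field tangent to $H$ annihilates $b$ on the dense set $H\cap\{b\ne0\}$, and hence on $H$. Since $b$ is real, the conjugate fields and the commutators annihilate it too. Thus $b|_H$ is a nonzero constant. In particular $b(0)\ne0$, so the weighted homogeneous polynomial $b$ is a nonzero constant. Then $u_w(0)\ne0$, and $F$ is CR transversal at $0$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{T2}]
We use the normal form of Chern-Moser \cite{CM}. If $\tilde M$ is real analytic, there are holomorphic coordinates centered at $q$ in which it has a defining function
$$\tilde\rho=-\Im\tilde w+|\tilde z|_\ell^2+\sum_{i,j\ge2}N_{ij}(\tilde z,\bar{\tilde z},\Re\tilde w),$$
where the series converges and $N_{ij}$ has bi-degree $(i,j)$ in $(\tilde z,\bar{\tilde z})$. If $\tilde M$ is smooth, truncating the formal normalization gives the same expression with a finite sum, plus a smooth remainder $\mathcal E=O(|\tilde Z|^{k+3})$. In both cases $N_{22}(\tilde z,\bar{\tilde z},0)=-\frac14\mathcal S_q(\tilde z)$.

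Choose $v\in\C^{N-1}$ with $|v|^2_\ell=0$ and $\mathcal S_q(v)>0$. Choose $v^*$ with $|v^*|_\ell^2=0$ and $\langle v^*,\bar v\rangle_\ell=i/2$. On the orthogonal complement of $v$ and $v^*$, the form has $\ell-1$ negative and $N-2-\ell\ge n-1-\ell$ positive eigenvalues. So this complement contains orthogonal vectors $v_2,\dots,v_{n-1}$ with $|v_j|_\ell^2=-1$ for $j\le\ell$ and $|v_j|^2_\ell=1$ for $j>\ell$. Define
$$\zeta(z,w)=v+wv^*+\sum_{j=2}^{n-1}z_jv_j,\qquad F(z,w)=\big(z_1\zeta(z,w),0\big).$$
Then $\tilde\rho\circ F=|z_1|^2\rho$, where
$$\rho=|\zeta|_\ell^2+\sum_{i,j\ge2}z_1^{i-1}\bar z_1^{\,j-1}N_{ij}(\zeta,\bar\zeta,0)+|z_1|^{-2}\mathcal E\circ F .$$
In the real analytic case the last term is absent and $\rho$ is real analytic. In the smooth case, the derivatives of order $m\le k$ of the last term are $O(|z_1|^{k+1-m})$. So that term extends by zero across $z_1=0$ as a $C^k$ function. In both cases
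$$\rho=-\Im w-\tfrac14\mathcal S_q(v)|z_1|^2-\sum_{j=2}^\ell|z_j|^2+\sum_{j=\ell+1}^{n-1}|z_j|^2+o(|Z|^2).$$
Since $\mathcal S_q(v)>0$, the hypersurface $M=\{\rho=0\}$ is Levi non-degenerate of signature $\ell$ near $0$. The identity $\tilde\rho\circ F=|z_1|^2\rho$ shows that $F(M)\subset\tilde M$, and that $F$ is neither CR transversal nor totally degenerate at $0$.
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{C}]
Suppose that $\tilde M$ is semi-negative everywhere. The points of $M$ where $F$ is CR transversal and those where it is totally degenerate form two disjoint open sets. By Theorem \ref{T1} they cover $M$, so one of them is all of $M$. At a CR transversal point $F$ is a local embedding, by Proposition \ref{gauss}.

The converse follows from Theorem \ref{T2}. Indeed, the map constructed there is constant on $M\cap\{z_1=0\}$, so it is not a local embedding at $0$.
\end{proof}

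We turn to Theorem \ref{T3}. We keep the notations of Section 3, now with $M$ smooth. Put $\Sigma=\{f_-=0\}$. Every irreducible component of $\Sigma$ has dimension at least $n-\ell$. By \eqref{pos}, $u$ is subharmonic along holomorphic discs in $\Sigma$. By \eqref{norm},
\begin{equation}\label{lower}
u\ge-\Im g+\tfrac12|F|^2\quad\text{on }\Sigma\text{ near }0 .
\end{equation}

\begin{lemma}\label{fin}
If $0$ is an isolated point of $F^{-1}(0)$, then $F$ is CR transversal at $0$.
\end{lemma}

\begin{proof}
{\bf Step 1:} {\it For one of the signs $\sigma=\pm1$, we have $u\le0$ on $\Sigma\cap\{\sigma\rho\le0\}$ near $0$.}

Let $\Phi=(f_-,g)$ and $W=\Phi^{-1}(0)$. By \eqref{lower}, $u>0$ on $W\setminus\{0\}$, so $W\cap M=\{0\}$ near $0$. Lemma \ref{min}(2) gives $\dim_0W\le k:=n-\ell-1$. Note that $k\ge1$. Choose a linear map $\pi:\C^n\to\C^k$ such that $\Psi=(\Phi,\pi)$ has an isolated zero at $0$. Then $\Psi$ is a finite branched covering from a small neighborhood $\Omega$ of $0$ onto a product of balls $B'\times B''\subset\C^{\ell+1}\times\C^k$ centered at $0$, with $\Psi^{-1}(0)=\{0\}$.

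The set $\Psi(M\cap\Omega)$ is closed in $B'\times B''$. By \eqref{lower}, it misses $\{0\}\times(B''\setminus\{0\})$, and it misses $\{(0,-i\nu)\}\times B''$ for all $\nu>0$. Fix $0<\alpha_1<\alpha_2$ smaller than the radius of $B''$. By compactness there are a ball $B_1\subset B'$ centered at $0$ and a ball $B_2\subset B_1$ such that $\Psi(M\cap\Omega)$ misses the Hartogs figure
$$D=\big(B_1\times\{\alpha_1<|y|<\alpha_2\}\big)\cup\big(B_2\times\{|y|<\alpha_2\}\big).$$
The set $D$ is connected, and holomorphic functions on $D$ extend to $\hat D=B_1\times\{|y|<\alpha_2\}$. The set $\Omega_1=\Psi^{-1}(\hat D)$ is connected, because each of its components maps onto $\hat D$ and so contains $0$.

Split $\Psi^{-1}(D)$ into the open sets $\Omega_\pm$ on which $\pm\rho>0$. Suppose that both are nonempty. Then each is a finite branched covering of $D$. Pick $x_-\in\Omega_-$ and a linear function $\lambda$ that is injective on $\Psi^{-1}(\Psi(x_-))$. Counting multiplicities, set
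$$Q(T,\eta)=\prod_{x\in\Omega_+,\ \Psi(x)=\eta}(T-\lambda(x)),\qquad\eta\in D .$$
The coefficients of this polynomial in $T$ are holomorphic on $D$, so they extend to $\hat D$. The function $Q(\lambda(x),\Psi(x))$ is then holomorphic on $\Omega_1$. It vanishes on $\Omega_+$ but not at $x_-$, which is impossible. Hence $\sigma\rho>0$ on $\Psi^{-1}(D)$ for one sign $\sigma$.

Now let $x\in\Sigma\cap\Omega_1$ with $\sigma\rho(x)\le0$. The analytic set $A=\Omega_1\cap\Phi^{-1}(\Phi(x))$ lies in $\Sigma$ and has dimension at least $k\ge1$ at each point. The set $A\cap\{\sigma\rho\le0\}$ is compact, being a closed subset of $\Psi^{-1}(\{\Phi(x)\}\times\{|y|\le\alpha_1\})$. On its boundary in $A$ we have $\rho=0$, and so $u=0$. The maximum principle on $A$ gives $u(x)\le0$.

\medskip
{\bf Step 2:} {\it An application of the Hopf lemma.}

Put $\psi=\psi_\sigma$ and $w_1=\sigma w-iw^2$. Let $\Pi$ be a linear subspace of dimension $\ell+1$ on which $\sigma|z|^2_\ell-|w|^2$ is negative definite. Since $\dim_0(\Sigma\cap\Pi)\ge1$, there is a nonconstant holomorphic curve $\gamma$ in $\Sigma\cap\Pi$ with $\gamma(0)=0$. Let $m$ and $\mu\le\infty$ be the vanishing orders of $\gamma$ and $w_1\circ\gamma$. By \eqref{psi}, there are $c,C>0$ such that, for small $t$,
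\begin{equation}\label{curve}
-C|t|^{2m}\le\psi(\gamma(t))+\Im w_1(\gamma(t))\le-c|t|^{2m}.
\end{equation}
Let $\varphi=u\circ\gamma$. Then $\varphi(0)=0$, and by Step 1, $\varphi\le0$ wherever $\psi\circ\gamma\le0$. Since $F\circ\gamma$ is nonconstant, \eqref{pos} gives $\varphi_{t\bar t}>0$ for small $t\ne0$.

If $\mu>2m$, then \eqref{curve} gives $\varphi\le0$ near $0$, contrary to the maximum principle. So $\mu\le2m$. After a change of parameter, $w_1(\gamma(t))=t^\mu$. By \eqref{curve}, the function $\varphi(\zeta^{1/\mu})$ is nonpositive on a small upper half disc. It is strictly subharmonic there and tends to $0$ at $\zeta=0$. By the Hopf lemma, there is $c'>0$ with $\varphi(t_s)\le-c's$ for small $s>0$, where $t_s=(is)^{1/\mu}$.

On the other hand, $|\psi(\gamma(t_s))|=O(s)$, by \eqref{curve} and $\mu\le2m$. Since $u=a\psi$ with $a$ smooth, it follows that $a(0)\ne0$. Thus $du(0)\ne0$.
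\end{proof}

The first half of the next proof is a standard argument with formal Segre varieties; compare \cite{BR}.

\begin{lemma}\label{nonfin}
If $0$ is not an isolated point of $F^{-1}(0)$, then $F^{-1}(0)=\Sigma$ as germs at $0$.
\end{lemma}

\begin{proof}
Write $u=a\rho$ with $a$ smooth. Take Taylor series at $0$, denoted by the same letters, and replace $\bar Z$ by an independent variable $\Xi=(\chi,\eta)$. Then
$$\tilde\rho(F(Z),\bar F(\Xi))=a(Z,\Xi)\rho(Z,\Xi).$$
The equation $\rho(Z,\Xi)=0$ has the formal solution $w=Q(z,\Xi)=\eta+2i\langle z,\chi\rangle_\ell+O(3)$. In particular, the formal map $\Xi\mapsto(Q,Q_z)(0,\Xi)$ is invertible.

Let $\gamma$ be a nonconstant holomorphic curve in $F^{-1}(0)$ with $\gamma(0)=0$. Here $\bar F$ and $\bar\gamma$ denote the series with conjugated coefficients. Put
$$\theta(z,t)=Q(z,\bar\gamma(t)),\qquad G(Z)=\tilde\rho(F(Z),0).$$
The invertibility above gives $\theta_t\not\equiv0$. Since $\bar F\circ\bar\gamma=0$, we have $G(z,\theta(z,t))=0$. Differentiating repeatedly in $t$ and cancelling $\theta_t$, we get $(\p_w^jG)(z,\theta(z,t))=0$ for all $j$. Setting $t=0$ shows that $G=0$.

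By \eqref{norm}, $\tilde\rho(\tilde Z,0)=\frac i2\tilde w+O(3)$. So $g\in I^3\,\C[[Z]]$, where $I\subset\C\{Z\}$ is the ideal generated by the components of $F$. Since $\C[[Z]]$ is faithfully flat over $\C\{Z\}$, we have $g\in I^3$, and hence $|g|\le C|F|^3$. Now \eqref{lower} gives $u\ge\frac14|F|^2$ on $\Sigma$ near $0$.

Thus $\Sigma\setminus F^{-1}(0)$ misses $M$ near $0$. By Lemma \ref{min}(2), every irreducible component of the germ $\Sigma$ is contained in $F^{-1}(0)$. The reverse inclusion is clear.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{T3}]
Suppose that $F$ is not CR transversal at $p=0$. By Lemma \ref{fin}, $0$ is not isolated in $F^{-1}(0)$. By Lemma \ref{nonfin}, this fiber is defined by the $\ell$ equations $f_1=\dots=f_\ell=0$. So all its components have dimension at least $n-\ell$. Conversely, a CR transversal map is a local embedding by Proposition \ref{gauss}, and hence is finite.
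\end{proof}

We close with three examples, in which $|\cdot|$ is the Euclidean norm.

\begin{example}\label{E1}
Let $\tilde M$ be the graph $\Im\tilde w=|\tilde z|_\ell^2+|\tilde z|^4+\mathcal E(\tilde z,\bar{\tilde z},\Re\tilde w)$, where $\mathcal E$ is any smooth real function that is $O(5)$. At $0$ we have $R_{\tilde\rho}(v)=4|v|^4$ on null vectors. By compactness and \eqref{sign}, $\tilde M$ is semi-negative near $0$, so Theorem \ref{T1} applies. If $\mathcal E$ is not real analytic at $0$, then $\tilde M$ has no CR transversal holomorphic map into any hyperquadric near $0$, since such a map would give it a real analytic defining function. So Theorem \ref{T1} does not reduce to the hyperquadric case.
\end{example}

\begin{example}\label{E2}
Write $z=(z_-,z_+)\in\C^\ell\times\C^{n-1-\ell}$. Use target coordinates $(x,y,\phi,\tilde w)$ with $x,y\in\C^\ell$ and $\phi\in\C^{\ell(n-1-\ell)}$, and put
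$$\tilde\rho=-\Im\tilde w-\Im\sum_{j=1}^\ell y_j\bar x_j+|\phi|^2-|x|^4,\qquad F=(z_-,\ wz_-,\ z_-\otimes z_+,\ 0).$$
The target has signature $\ell$, and $\tilde\rho\circ F=|z_-|^2\rho_0$. So $F$ sends $H^n_\ell$ into it, and is neither CR transversal nor totally degenerate at $0$. The fiber $F^{-1}(0)=\{z_-=0\}$ has dimension exactly $n-\ell$. For $\ell=1$ the target is a Winkelmann hypersurface; see \cite{RS} for CR transversal maps into these. Taking $n=3$ gives a counterexample to the conjecture with $(n,N)=(3,4)$, the lowest possible dimensions.
\end{example}

\begin{example}\label{E3}
In Theorem \ref{T1} it is not enough to assume semi-negativity at the point $F(p)$ alone. Let $M=\{(z,\zeta)\in\C^\ell\times\C^{n-\ell}:|\zeta|^2-|z|^2=1\}$, which has signature $\ell$. With $x,y\in\C^\ell$, $\phi\in\C^{n-\ell}$ and $m\ge3$, put
$$\tilde\rho=-\Im\tilde w-\Im\sum_{j=1}^\ell y_j\bar x_j+|\phi|^2-|x_1|^{2m}(1+|x|^2),\qquad F=(z,\ 0,\ z_1^m\zeta,\ 0).$$
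Then $\tilde\rho\circ F=|z_1|^{2m}(|\zeta|^2-|z|^2-1)$. At the points of $M$ with $z=0$, the map $F$ is neither CR transversal nor totally degenerate. These points are sent to the origin, where $\mathcal S_0=0$.
\end{example}

Theorems \ref{T1} and \ref{T2} thus locate the points of $\tilde M$ at which the dichotomy can fail. They include the open set where $\tilde M$ is not semi-negative, and they lie in its closure. Example \ref{E3} shows that boundary points of this set can occur. We do not decide which ones do. In this connection, the closing remark of \cite{HZZ} proves the dichotomy at the center of certain $U(N-1,\ell)$-invariant targets, with no condition on the curvature nearby.

\end{document}
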